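# Flat flows are Brakke flows in every dimension and for any number of phases

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every limit of the Almgren–Taylor–Wang minimizing movement scheme is a Brakke flow whose mean curvature transports the phases. No energy convergence is assumed. The result holds in every dimension, for any number of phases, for all surface tensions satisfying the strict triangle inequality, and for every smooth uniformly convex norm as anisotropy. It was known for two isotropic phases in dimension at most seven. As a consequence, the multiphase scheme converges to the classical flow of planar networks with triple junctions for as long as that flow stays regular. The main tool is a De Giorgi identity for variational interpolants that is local in space.

## 1. Introduction

### 1.1 The scheme

Fix $n,N\ge2$ and a symmetric matrix of surface tensions $\sigma_{ij}=\sigma(i,j)$. We assume $\sigma_{ii}=0$, $\sigma_{ij}>0$ for $i\ne j$, and
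$$\sigma_{ij}<\sigma_{ik}+\sigma_{kj}\qquad\text{for distinct }i,j,k .$$
Fix a norm $\Phi$ on $\mathbb R^n$ that is smooth away from $0$, with $D^2(\Phi^2)$ positive definite. The *isotropic* case is $\Phi=|\cdot|$.

A *partition* is a map $u:\mathbb R^n\to\{1,\dots,N\}$ that equals $N$ outside a bounded set and whose phases $E_i(u)=\{u=i\}$ have finite perimeter. Put $\Sigma_{ij}=\partial^*E_i\cap\partial^*E_j$, with unit normal $\nu_{ij}$ pointing into $E_j$. Define
$$\mu_u=\sum_{i<j}\sigma_{ij}\,\mathcal H^{n-1}\llcorner\Sigma_{ij},\qquad e_u=\Phi(\nu)\mu_u,\qquad \mathcal E(u)=e_u(\mathbb R^n),\qquad \Gamma_u=\operatorname{spt}\mu_u .$$

Let $v$ be a nonconstant partition with $|\Gamma_v|=0$, and let $d=\operatorname{dist}(\cdot,\Gamma_v)$. Off $\Gamma_v$ we use the locally constant representative of $v$. We treat two choices for the cost $c_i(x)$ of assigning label $i$ to the point $x$.

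* **(A)** $c_i(x)=\sigma(i,v(x))\,d(x)$.
* **(B)** All $\sigma_{ij}=1$ for $i\neq j$, and $c_i=\frac12(\mathrm{sd}_i+d)$. Here $\mathrm{sd}_i$ is the signed distance to $\partial E_i(v)$, negative inside. If $|E_i(v)|=0$, then $c_i\equiv+\infty$.

Write $c_w(x)=c_{w(x)}(x)$ and
$$D(w)=\int c_w\,dx,\qquad \mathcal F_s(w)=\mathcal E(w)+\frac1sD(w).$$
For $N=2$, both choices give the scheme of Almgren–Taylor–Wang [ATW] and Luckhaus–Sturzenhecker [LS]. In case (B),
$$D(w)=\frac12\sum_i\int_{E_i(w)\triangle E_i(v)}\operatorname{dist}(x,\partial E_i(v))\,dx,$$
which is the scheme of Bellettini–Kholmatov [BK].

A *discrete flow* with step $h$ starts from $u^0=u^\circ$ and takes $u^k$ to be any minimizer of $\mathcal F_h$ with $v=u^{k-1}$. A constant iterate stays constant. We set $u^h(t)=u^{\lfloor t/h\rfloor}$. The $L^1$ limits as $h\to0$ are called *flat flows*. The problem, which goes back to [ATW, LS], is to show that they move by mean curvature.

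### 1.2 Previous results

**Two phases.** Luckhaus and Sturzenhecker [LS] obtained a distributional (BV) solution under the assumption that no perimeter is lost in the limit. The corresponding anisotropic result [CDM] makes the same assumption. De Philippis and Laux [DL] verified it for mean convex data.

The best unconditional result is due to De Gennaro and Stuvard [DS]. For $N=2$, $\Phi=|\cdot|$ and $n\le7$, they show that the scheme converges to an integral Brakke flow whose mean curvature transports the sets. Their proof uses curvature estimates derived from the stable Bernstein theorem, which restricts the dimension. It also uses a calibration from Chambolle's level-set formulation, which is specific to two phases.

**Several phases.** Bellettini and Kholmatov [BK] proved that flat flows exist and are $\frac1{n+1}$-Hölder in time. They proved consistency with the smooth flow when the bounded phases are at positive distance from each other, so that there are no junctions.

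**Other approximations.** Multiphase Brakke flows have been constructed by other methods in [KT, ST, SW, LT]. Elliptic regularization of anisotropic flows is studied in [ADMS].

### 1.3 New results

We regard $(n-1)$-varifolds as measures in the variables $(x,\pm\nu)$. Let $V_u$ be the rectifiable varifold with weight $\mu_u$. A varifold $V$ has *mean curvature* $H$, relative to $\Phi$, if for all $X\in C^1_c$
$$\delta V(X):=\int\big(\Phi(\nu)\operatorname{div}X-\nu\cdot DX\,\nabla\Phi(\nu)\big)\,dV=-\int H\cdot X\,d\|V\| .$$
Put $A(\nu)H=(H\cdot\nu)\nabla\Phi(\nu)$. In the isotropic case, $A(\nu)H=H$ whenever $H$ is normal.

**Theorem 1.** *Let $u^\circ$ be a partition with $|\Gamma_{u^\circ}|=0$. Take any sequence $h\to0$ and any discrete flows of type (A) or (B) starting from $u^\circ$. Along a subsequence there are partitions $u(t)$ and measures $e_t$ with the following properties.*

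**(a)** *For every $t\geq 0$, $u^h(t)\to u(t)$ in $L^1$ and $e_{u^h(t)}\rightharpoonup e_t\ge e_{u(t)}$. Moreover $e_t\rightharpoonup e_0=e_{u^\circ}$ as $t\downarrow0$, and*
$$|\{u(t)\ne u(t')\}|\le C\,\mathcal E(u^\circ)\,|t-t'|^{1/2}.$$

**(b)** *For a.e. $t$, $e_t=\Phi(\nu)\mu_t$, where $\mu_t$ is the weight of a rectifiable varifold $V_t$. This varifold has a normal mean curvature $H$, and $\int_0^\infty\!\int|H|^2d\mu_t\,dt\le\mathcal E(u^\circ)$. If $\Phi=|\cdot|$ and the $\sigma_{ij}$ are integers, then $V_t$ is integral.*

**(c)** *(Brakke's inequality.) For all $0\le t_1<t_2$ and $0\le\varphi\in C^1_c(\mathbb R^n\times[0,\infty))$,*
$$\int\varphi\,de_t\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(-\varphi|H|^2+\nabla\varphi\cdot A(\nu)H+\Phi(\nu)\,\partial_t\varphi\Big)\,d\mu_t\,dt .$$

**(d)** *(Transport.) Let $\nu_i$ be the outer normal of $E_i(t)=E_i(u(t))$. For all $i$, all $0\le t_1<t_2$ and all $\varphi\in C^1_c(\mathbb R^n\times[0,\infty))$,*
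$$\int_{E_i(t)}\varphi\,dx\,\Big|_{t_1}^{t_2}=\int_{t_1}^{t_2}\Big(\int_{E_i(t)}\partial_t\varphi\,dx+\int_{\partial^*E_i(t)}\varphi\,H\cdot\nu_i\,d\mathcal H^{n-1}\Big)dt .$$

To my knowledge, Theorem 1 is new in each of the three cases $n\ge8$, $N\ge3$, and anisotropic $\Phi$. The next result gives consistency in the presence of triple junctions.

**Theorem 2.** *Let $\Phi=|\cdot|$. Suppose that $u^\circ$ is the initial value of a flow $\bar u$ on $[0,T]$ that has a gradient-flow calibration (see Section 8). Then $e_t=\mu_{u(t)}$ for all $t\le T$, so no energy is lost in the limit.*

*In particular, let $\bar u$ be a strong solution of the planar network flow in the sense of [FHLS], or a smoothly evolving double bubble in $\mathbb R^3$ in the sense of [HL]. Let the tensions be admissible in the sense of those papers, for example all equal. Then, for all $t\le T$ and without passing to subsequences,*
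$$u^h(t)\to\bar u(t)\ \text{ in }L^1,\qquad \mathcal E(u^h(t))\to\mathcal E(\bar u(t)).$$

We do not claim that energy convergence holds for general data.

### 1.4 The idea

De Giorgi's variational interpolants are the minimizers of $\mathcal F_s$ for $0<s\le h$. Mielke and Rossi [MR] compare minimizers at neighbouring values of $s$. They show that De Giorgi's energy estimate becomes an *identity* when the slope is replaced by a force selected through the optimality condition.

Their Banach-space theorems do not apply to partitions, but we use the same idea locally in space. Duality selects a vector field $Z$ that turns the comparison of neighbouring interpolants into an identity between measures (Section 5). At first we know only a pointwise bound on $Z$. Testing the identity shows that this bound is almost attained in the normal direction, and this determines $Z$ (Section 6). We need regularity only near most points of the interface, so junctions and other singularities are never analysed.

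Localized variational interpolants were used by Laux and Otto [LO] in their conditional result for thresholding. Calibrations and the dual formulation of $\int|H|^2$ also appear in [DS].

## 2. Conventions and cited results

Constants $c,C>0$ depend on $n,N,\sigma,\Phi$, and on the parameters $\Lambda$ and $L$ where these occur. We write $P$ for perimeter and $P_\Phi$ for $\Phi$-perimeter. We use the standard calculus of sets of finite perimeter [AFP, Ma].

Since $\sigma_{ij}=\max_k|\sigma_{ik}-\sigma_{jk}|$, the measure $e_u$ is the least upper bound of the measures $\Phi(D\sigma(u,k))$. Hence $u\mapsto e_u(U)$ is $L^1$-lower semicontinuous for every open set $U$.

We use two further results.

**(R) Regularity.** *Let $U$ be open. Suppose that $P_\Phi(F_k;U)\le P_\Phi(F';U)+\Lambda|F_k\triangle F'|$ whenever $F_k\triangle F'\Subset U$, and that $F_k\to F$ in $L^1(U)$. Then the boundaries converge in $U$ in the Kuratowski sense. Each point of $U\cap\partial^*F$ has a neighbourhood in which $F$ and, for large $k$, $F_k$ are subgraphs of $C^1$ functions $f$ and $f_k$, with $f_k\to f$ in $C^1$.*

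See [Ma, Theorems 21.14, 26.3, 26.6] for the isotropic case and [Bo, DuS] for general $\Phi$.

**(K) Compactness.** *Let $V_k$ be rectifiable varifolds supported in a fixed compact set. Suppose their densities are bounded below by a positive constant, and their masses and the total variations of $\delta V_k$ are bounded. Then every varifold limit is rectifiable. If $\Phi=|\cdot|$ and the $V_k$ are integral, so is the limit.*

In the isotropic case this is Allard's theorem [Si, §42]. For general $\Phi$ it follows from the anisotropic Michael–Simon inequality [DGPR, Theorem 1.6] (see also [FT]) together with [DP, Proposition 1.9]. The atomic condition required there holds because $\Phi$ is strictly convex [DDG]. For $n=2$, apply the result to $V_k\times[0,1]$ with the norm $(\Phi^2+p_3^2)^{1/2}$. The isotropic case of our theorems does not depend on these recent preprints.

## 3. Almost minimal partitions

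Call a partition $w$ *$(\Lambda,\ell)$-minimal* if
$$e_w(B)\le e_{w'}(B)+\frac\Lambda\ell\,|\{w\ne w'\}|$$
for every ball $B$ of radius $\ell$ and every partition $w'$ such that

* $\{w\ne w'\}\Subset B$, and
* $w'$ uses in $B$ only labels that $w$ takes on a subset of $B$ of positive measure.

Part (a) of the next lemma is a version of the infiltration lemma of White and Leonardi [Wh, Le].

**Lemma 1.** *Let $w$ be $(\Lambda,\ell)$-minimal and let $0<\rho\le\ell$.*

(a) *There is a constant $\varepsilon_0>0$ such that, if $|\{w\notin\{i,j\}\}\cap B_\rho(x)|\le\varepsilon_0\rho^n$, then $w\in\{i,j\}$ a.e. in $B_{\rho/2}(x)$. The case $i=j$ is allowed.*

(b) *$\mu_w(B_\rho(x))\le C\rho^{n-1}$ for all $x$, and $\mu_w(B_\rho(x))\ge c\rho^{n-1}$ for $x\in\Gamma_w$. In particular $|\Gamma_w|=0$.*

*Proof.* (a) If one of the two labels does not occur in $B_\ell(x)$, we drop it. Put $F=\{w\notin\{i,j\}\}$ and $m(t)=|F\cap B_t(x)|$. We claim that for a.e. $t<\rho$,
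$$P(F;B_t)\le Cm'(t)+C\ell^{-1}m(t).\tag{1}$$
If $i=j$, this follows by replacing $w$ with $i$ in $B_t$.

If $i\neq j$, put
$$g(k)=\frac{\sigma_{ik}-\sigma_{jk}+\sigma_{ij}}{2\sigma_{ij}}\in[0,1],$$
so that $g(i)=0$ and $g(j)=1$. For $p\in(0,1)$, relabel $k$ inside $B_t$ as $i$ if $g(k)<p$, and as $j$ otherwise. Averaged over $p$, the new tension on $\Sigma_{kk'}\cap B_t$ is
$$\sigma_{ij}|g(k)-g(k')|\le\tfrac12\big(|\sigma_{ik}-\sigma_{ik'}|+|\sigma_{jk}-\sigma_{jk'}|\big)\le\sigma_{kk'} .$$
The last inequality is strict unless $\{k,k'\}=\{i,j\}$. So the average gain in $B_t$ is at least $cP(F;B_t)$. The new interface on $\partial B_t$ costs at most $Cm'(t)$. This proves (1).

By (1) and the isoperimetric inequality, $m^{1-1/n}\le Cm'+C\ell^{-1}m$. Since $m^{1/n}\le\varepsilon_0^{1/n}\ell$, the last term can be absorbed. Thus $(m^{1/n})'\ge c$ wherever $m>0$. If $m(\rho/2)>0$, then $m(\rho)\ge(c\rho/2)^n$, which is impossible for small $\varepsilon_0$.

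(b) For the upper bound, replace $w$ in $B_t$, $t<\rho$, by a label that occurs there. For the lower bound, suppose $\rho^{1-n}\mu_w(B_\rho(x))$ is small. By the relative isoperimetric inequality, one phase fills all of $B_\rho(x)$ except for volume $\varepsilon_0\rho^n$. By (a), $x\notin\Gamma_w$. ∎

A *flat configuration at $x$* is a map $\pi$ equal to $i$ on $\{z<0\}$ and to $j\ne i$ on $\{z>0\}$. Here $(y,z)\in\mathbb R^{n-1}\times\mathbb R$ are orthonormal coordinates centred at $x$. In these coordinates let $Q_\rho=\{|y|<\rho,\ |z|<\rho\}$.

We call $w$ *$(\gamma,r)$-flat at $x$* if $|\{w\ne\pi\}\cap B_{40r}(x)|\le\gamma r^n$ for some flat configuration $\pi$ at $x$.

**Lemma 2.** *Given $\Lambda$ and $\varepsilon\in(0,1)$, there are $0<\vartheta\le\gamma\le\frac1{100}$ such that the following holds for every $(\Lambda,\ell)$-minimal $w$.*

(a) *Let $r\le\gamma\ell$ and $|\{w\ne\pi\}\cap B_{40r}(x)|\le2\gamma r^n$, where $\pi$ is a flat configuration at $x$. Then in $Q_{10r}$, $w$ equals $i$ below and $j$ above the graph of a $C^1$ function $f$ with $|f|\le\varepsilon r$ and $|\nabla f|\le\varepsilon$.*

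(b) *The set of points at which $w$ is not $(\gamma,\vartheta\ell)$-flat has $\mu_w$-measure at most $\varepsilon\,\mathcal E(w)$.*

*Proof.* (a) Take counterexamples with $\gamma\to0$, normalized so that $r=1$ and $\pi$ is fixed. By Lemma 1(a), they eventually take only the values $i,j$ in $B_{20}$. Their phases $E_i$ then satisfy the hypothesis of (R) in $B_{20}$ and converge to a half-space. So (R) gives a contradiction.

(b) Fix $\gamma$ from (a) and scale to $\ell=1$. By Lemma 1(b), $\Gamma_w$ is covered by at most $C\mathcal E(w)$ balls of radius $\frac12$. It therefore suffices to prove the following claim. *If $w_k$ are $(\Lambda,1)$-minimal and $\vartheta_k\to0$, then the $\mu_{w_k}$-measure of the points of $\overline B_{1/2}$ at which $w_k$ is not $(\gamma,\vartheta_k)$-flat tends to zero.*

Along a subsequence, $w_k\to w$ in $L^1(B_1)$ and in $L^1(\partial B_\rho)$ for a.e. $\rho<1$. For large $k$, every label of $w$ occurs in $w_k|_{B_1}$. Replacing $w_k$ by $w$ in $B_\rho$ gives $\limsup e_{w_k}(B_\rho)\le e_w(B_\rho)$. Together with lower semicontinuity, this shows $e_{w_k}\rightharpoonup e_w$ in $B_1$.

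At a point $x\in\Sigma_{ij}(w)$, all other phases have density zero. By Lemma 1(a), for large $k$ the $w_k$ take only the values $i,j$ in a fixed ball about $x$. By (R), their interfaces near $x$ are graphs with equicontinuous gradients. Hence $x$ has an open neighbourhood $U_x$ such that, for large $k$, $w_k$ is $(\gamma,\vartheta_k)$-flat at every point of $\Gamma_{w_k}\cap U_x$.

A finite union $U$ of such neighbourhoods makes $e_w(\overline B_{1/2}\setminus U)$ as small as we wish. Since $\limsup e_{w_k}(\overline B_{1/2}\setminus U)\le e_w(\overline B_{1/2}\setminus U)$, the claim follows. ∎

## 4. Estimates for one minimization

In both cases (A) and (B), each $c_i$ is either identically $+\infty$ or nonnegative and $C$-Lipschitz. Moreover $\min_ic_i\equiv0$, and off $\Gamma_v$ we have
$$c_{v(x)}(x)=0,\qquad c_i(x)\ge c\,d(x)\quad\text{for }i\ne v(x).\tag{2}$$

**Lemma 3.** *Let $v$ be nonconstant, with $|\Gamma_v|=0$ and $v=N$ outside a closed cube $K$. Then $\mathcal F_s$ has minimizers, and they equal $N$ outside $K$.*

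*If $h/L\le s\le h$, every minimizer $w$ is $(\Lambda,\sqrt h)$-minimal, where $\Lambda$ depends only on $n,N,\sigma,\Phi,L$. Its mean curvature is*
$$H=\frac{c_i-c_j}{s\,\sigma_{ij}}\,\nu_{ij}\quad\text{on }\Sigma_{ij}(w),\tag{3}$$
*and*
$$\int\big(s^2|H|^2+d^2\big)\,d\mu_w\le C\,D(w).\tag{4}$$

*Proof.* **Existence.** Let $\Pi$ be an open half-space disjoint from $K$, with inner unit normal $p$. Let $w$ be a partition with $D(w)<\infty$, and put $g=\sigma(w,N)$. Let $g^-$ be the trace of $g$ on $\partial\Pi$ from outside $\Pi$. If we replace $w$ by $N$ in $\Pi$, the new energy in $\overline\Pi$ is
$$\Phi(p)\int_{\partial\Pi}g^-\,d\mathcal H^{n-1}=-\nabla\Phi(p)\cdot Dg(\overline\Pi)\le e_w(\overline\Pi).$$
The replacement strictly decreases $D$ unless it changes nothing. So we may restrict to partitions equal to $N$ outside $K$, and the direct method applies. Formula (3) is the first variation of $\mathcal F_s$.

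**A pointwise bound.** Let $w$ be a minimizer. Suppose every ball about $x$ meets $E_i(w)$ in positive measure, and $R:=c_i(x)>0$. We claim that
$$R\le C\sqrt s,\qquad\int_{B_R(x)}c_w\,dx\ge cR^{n+1}.\tag{5}$$

We will find a constant $\theta\in(0,1)$ and a set of labels $I\ni i$ with two properties. First, $c_k\ge\theta R$ on $B_{\theta R}(x)$ for all $k\in I$. Second, $F=\{w\in I\}$ and $m(\rho)=|F\cap B_\rho(x)|$ satisfy
$$P(F;B_\rho)+\frac Rs\,m(\rho)\le Cm'(\rho)\qquad\text{for a.e. }\rho<\theta R.\tag{6}$$

In case (A), $R$ is comparable to $d(x)$, and $v$ equals some $j\ne i$ on $B_{d(x)}(x)$. Take $I=\{k:k\ne j\}$. Replacing $w$ by $j$ in $B_\rho$, for $\rho<d(x)/2$, gives (6).

In case (B), the numbers $c_k(x)$ include $0$ and $R$. So they leave a gap of length at least $R/N$ in $[0,R]$. Let $I$ consist of the labels above the gap. On $B_{R/(4N)}(x)$ we have $c_k-c_j\ge R/(2N)$ for $k\in I$ and $j\notin I$. Give $F\cap B_\rho$ to the label $j\notin I$ that has the largest interface with $F$ in $B_\rho$. Since all tensions are equal, this saves energy at least $cP(F;B_\rho)$ in $B_\rho$, and (6) follows.

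Since $m>0$, (6) and the isoperimetric inequality give $m(\rho)\ge c\rho^n$. This proves the second part of (5). Inserting this bound and $m'\le C\rho^{n-1}$ into (6) gives $R\rho\le Cs$ for $\rho<\theta R$, which proves the first part.

**Conclusion.** By (5), a label that occurs in a ball of radius $\sqrt h$ has cost at most $C\sqrt h$ on that whole ball. Since $s\ge h/L$, the partition $w$ is $(\Lambda,\sqrt h)$-minimal.

Apply the $5r$-covering lemma to the balls $B_{c_i(x)}(x)$ with $x\in\partial^*E_i(w)$ and $c_i(x)>0$. Let $R_\alpha\le C\sqrt h$ be the radii of the resulting disjoint balls. On each enlarged ball we have $c_i\le CR_\alpha$. By Lemma 1(b) and (5),
$$\int_{\partial^*E_i(w)}c_i^2\,d\mathcal H^{n-1}\le C\sum_\alpha R_\alpha^{n+1}\le CD(w).$$
By (2) and (3), $s|H|+d\le C(c_i+c_j)$ on $\Sigma_{ij}(w)$. This gives (4). ∎

In particular, discrete flows are well defined and stay in a fixed cube.

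Suppose now that $v$ is itself $(\Lambda,\sqrt h)$-minimal. Let $0<\tau\le\sqrt h$, let $0\le\zeta\le1$ be a Borel function, and let $\zeta^\tau(x)$ be its average over $B_{2\tau}(x)$. Then every partition $w$ satisfies
$$\int_{\{w\ne v\}}\zeta\,dx\le C\tau\int\zeta^\tau\,d\mu_v+\frac C\tau D(w).\tag{7}$$
On $\{d\ge\tau\}$ this follows from (2). At points $x$ with $d(x)<\tau$, use $1\le C\tau^{1-n}\mu_v(B_{2\tau}(x))$ and Fubini's theorem.

## 5. A local De Giorgi identity

**Lemma 4 (selection of the force).** *Let $w$ minimize $\mathcal F_s$, and let $w'$ be a partition with $D(w')<\infty$. There are a vector field $Z$ and a finite, compactly supported measure $\lambda\ge0$ with the following properties. For a.e. $x$,*
$$Z(x)\cdot p\le\sigma(w(x),w'(x))\,\Phi(p)\qquad\text{for all }p\in\mathbb R^n.\tag{8}$$
*For every Lipschitz function $\psi$,*
$$\int\psi\,d(e_w-e_{w'})+\frac1s\int\psi\,(c_w-c_{w'})\,dx+\int\psi\,d\lambda=\int Z\cdot\nabla\psi\,dx.\tag{9}$$

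*Proof.* Let $T(\psi)$ denote the first two terms of (9). Take $0\le\psi\in C_c^\infty$ and $t>0$. Compare $w$ with the partition that equals $w'$ on $\{\psi>t\}$ and $w$ elsewhere. For a.e. $t$ this gives
$$(e_w-e_{w'})(\{\psi>t\})+\frac1s\int_{\{\psi>t\}}(c_w-c_{w'})\,dx\le\int_{\{\psi=t\}}\sigma(w,w')\,\Phi\Big(\frac{\nabla\psi}{|\nabla\psi|}\Big)\,d\mathcal H^{n-1}.$$
Let $\mathcal Z$ be the set of fields satisfying (8). It is convex and weakly compact in $L^2$. Integrating in $t$ and using the coarea formula, we get
$$T(\psi)\le\int\sigma(w,w')\,\Phi(\nabla\psi)\,dx=\max_{Z\in\mathcal Z}\int Z\cdot\nabla\psi\,dx.\tag{10}$$

Given nonnegative $\psi_1,\dots,\psi_q\in C_c^\infty$, consider the compact convex set
$$\Big\{\Big(\int Z\cdot\nabla\psi_k\,dx-T(\psi_k)\Big)_{k\le q}:\ Z\in\mathcal Z\Big\}\subset\mathbb R^q .$$
It meets $[0,\infty)^q$. Otherwise, separation would give coefficients $p_k\ge0$ for which $\sum p_k\psi_k$ violates (10). By the finite intersection property, a single $Z\in\mathcal Z$ satisfies $T(\psi)\le\int Z\cdot\nabla\psi$ for all nonnegative $\psi\in C_c^\infty$.

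The difference of the two sides is a nonnegative distribution with compact support, hence a finite measure $\lambda$. Mollification extends (9) to Lipschitz $\psi$. ∎

In the rest of this section and in Section 6, we fix $h\le1$, an integer $L\geq 1$, and one step $k\ge2$ of a discrete flow. We assume that $v=u^{k-1}$ is nonconstant, since all estimates are trivial otherwise.

Put $s_l=lh/L$, $w_0=v$ and $w_L=u^k$. For $0<l<L$, let $w_l$ be any minimizer of $\mathcal F_{s_l}$. By Lemma 3, all of $w_0,\dots,w_L$ are $(\Lambda,\sqrt h)$-minimal. Let $H_l$ be the mean curvature of $w_l$ for $l\ge1$, and put
$$\Delta=\mathcal E(v)-\mathcal E(w_L),\qquad\Theta=h\,\mathcal E(v)+\Delta .$$

Apply Lemma 4 to $(w,w',s)=(w_l,w_{l-1},s_l)$, obtaining $Z_l$ and $\lambda_l$. Put $Z=\sum_lZ_l$ and $\lambda=\sum_l\lambda_l$. Summing over $l$ and using $c_{w_0}=0$ gives the **local De Giorgi identity**
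$$\int\psi\,d(e_{w_L}-e_v)+\sum_{l=1}^La_l\int\psi\,c_{w_l}\,dx+\int\psi\,d\lambda=\int Z\cdot\nabla\psi\,dx.\tag{11}$$
Here $a_l=s_l^{-1}-s_{l+1}^{-1}$ for $l<L$, and $a_L=1/h$. Note that
$$\sum_{l=1}^La_ls_l^2=\beta_Lh,\qquad\text{where }\ \beta_L=1+\frac1L\sum_{l=1}^{L-1}\frac l{l+1}\longrightarrow2\quad\text{as }L\to\infty.\tag{12}$$

Taking $\psi=1$ in (11) gives $\sum_l a_lD(w_l)+\lambda(\mathbb R^n)=\Delta$. Combine this with (4), and with (7) for $\tau=h$. For $1\le l\le L$ we get
$$D(w_l)\le Ch\Delta,\qquad h\int|H_l|^2d\mu_{w_l}\le C\Delta,\qquad|\{w_l\ne v\}|\le C\Theta .\tag{13}$$
By (8), $|Z_l|\le C\,1_{\{w_l\ne w_{l-1}\}}$. So (9) also gives
$$\Big|\int\psi\,d(e_{w_l}-e_v)\Big|\le C\|\psi\|_{C^1}\Theta .\tag{14}$$

## 6. The discrete Brakke inequality

**Proposition 5.** *For each $\varepsilon\in(0,1)$ there is $h_0>0$, depending only on $\varepsilon,L,n,N,\sigma,\Phi$, such that the following holds for $h<h_0$. For all $0\le\varphi\in C^2_c(\mathbb R^n)$ and $X\in C^1_c(\mathbb R^n;\mathbb R^n)$,*
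$$\begin{aligned}\int\varphi\,d(e_{w_L}-e_v)\le{}&h\int\nabla\varphi\cdot A(\nu)H_L\,d\mu_{w_L}\\&-\sum_{l=1}^La_ls_l^2\int\varphi\Big(H_l\cdot X-\tfrac12|X|^2\Big)d\mu_{w_l}+C\sqrt\varepsilon\,\Theta .\end{aligned}$$
*The constant $C$ may depend on bounds for $\|\varphi\|_{C^2}$ and $\|X\|_{C^1}$, but not on $\varepsilon$, $h$ or the step $k$.*

*Proof.* Take $\gamma$ and $\vartheta$ from Lemma 2, and put $r=\vartheta\sqrt h$.

**Step 1. The bad region is negligible.** Let $G$ be the set of $x\in\Gamma_v$ at which $v$ is $(\gamma,r)$-flat and
$$|\{w_l\ne v\}\cap B_{40r}(x)|\le\gamma r^n\qquad\text{for all }l .$$
Put $b=\mu_v(\Gamma_v\setminus G)$. Lemma 2(b) controls the points that fail the first condition. Fubini's theorem and the upper density bound control those that fail the second. Thus
$$b\le\varepsilon\mathcal E(v)+\frac{Cr^{n-1}}{\gamma r^n}\sum_l|\{w_l\ne v\}|\le\varepsilon\mathcal E(v)+\frac{C\Theta}{\gamma\vartheta\sqrt h}.$$
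So $hb\le2\varepsilon\Theta$ for small $h$.

Let $W=\{\operatorname{dist}(\cdot,G)\ge r\}$. If $x\in W$ and $d(x)<r/2$, then
$$\mu_v(B_r(x)\setminus G)=\mu_v(B_r(x))\ge cr^{n-1}.$$
Fubini's theorem and the upper density bound for $w_l$ then give $\mu_{w_l}(W\cap\{d<r/2\})\le Cb$. By (4) and (13), $\mu_{w_l}(\{d\ge r/2\})\le C\Delta/\vartheta^2$. Hence $h\mu_{w_l}(W)\le C\varepsilon\Theta$ for small $h$. By the Cauchy–Schwarz inequality and (13),
$$h\int_W(1+|H_l|)\,d\mu_{w_l}\le C\sqrt\varepsilon\,\Theta.\tag{15}$$

Next apply (7) with $\zeta=1_W$ and $\tau=h/\sqrt\varepsilon$. For small $h$ we have $2\tau\le r$, so $\zeta^\tau=0$ on $G$. Hence
$$\int_W|Z|\,dx\le C\sum_l|W\cap\{w_l\ne v\}|\le C\tau b+\frac{Ch\Delta}\tau\le C\sqrt\varepsilon\,\Theta.\tag{16}$$

**Step 2. The good cylinders.** Choose a maximal $r$-separated set $\{x_\alpha\}\subset G$. Choose Lipschitz functions $\zeta_\alpha\ge0$, supported in $B_{3r}(x_\alpha)$, such that
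$$|\nabla\zeta_\alpha|\le C/r,\qquad\sum_\alpha\zeta_\alpha\le1,\qquad\sum_\alpha\zeta_\alpha=1\ \text{ outside }W .$$
At each $x_\alpha$, Lemma 2(a) applies to all of $w_0,\dots,w_L$ with the same $\pi$. The resulting cylinders $Q_{10r}$ have bounded overlap.

Fix $\alpha$ and let $\mathbf n$ be the upward unit vector of its cylinder. In $Q_{10r}$, each $w_l$ equals $i$ below and $j$ above the graph of a function $f_l$, with $|f_l|\le\varepsilon r$ and $|\nabla f_l|\le\varepsilon$.

If $|y|<5r$ and $|z|\le\varepsilon r$, the points of $\Gamma_v$ nearest to $(y,z)$ lie on the graph of $f_0$. So at such points, in both cases (A) and (B),
$$d=(1+O(\varepsilon))\,|z-f_0(y)|,\qquad c_i=\sigma_{ij}\,d\,1_{\{z>f_0\}},\qquad c_j=\sigma_{ij}\,d\,1_{\{z<f_0\}}.\tag{17}$$
By (3), on the graph of $f_l$ over $\{|y|<5r\}$,
$$s_lH_l=(f_l-f_0)\,(\mathbf n+O(\varepsilon)).\tag{18}$$

**Step 3. The identity determines $Z$.** Put $\omega_l=1_{\{z<f_l\}}-1_{\{z<f_{l-1}\}}$, and let $S_l=Q_{5r}\cap\{\omega_l\ne0\}$ be the region between the two graphs. By (8), $Z_l=0$ on $Q_{5r}\setminus S_l$.

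Choose $\eta\in C^1_c(Q_{5r};[0,1])$ with $\eta=1$ on $Q_{3r}$ and $|\nabla\eta|\le C/r$. We test identity (9) for the pair $(w_l,w_{l-1})$ with
$$\psi=\eta\,|z-f_{l-1}(y)| .$$
This function is nonnegative and vanishes on $\Gamma_{w_{l-1}}$. The region $S_l$ has height at most $2\varepsilon r$, so $\eta$ varies by $O(\varepsilon)$ along its vertical segments. Therefore
$$\int\psi\,de_{w_l}=\sigma_{ij}\int\eta(y,f_l)\,|f_l-f_{l-1}|\,\Phi(-\nabla f_l,1)\,dy=\sigma_{ij}\Phi(\mathbf n)\int_{S_l}\eta\,dx+O(\varepsilon)|S_l| .$$

On $S_l$, both $\psi$ and $|c_{w_l}-c_{w_{l-1}}|$ are at most $C\varepsilon r$. Since $r^2\le Ls_l$, the cost term in (9) is $O(\varepsilon)|S_l|$. Also $\nabla\psi=\eta\,\omega_l\,\mathbf n+O(\varepsilon)$ on $S_l$. Dropping the term $\int\psi\,d\lambda_l\ge0$, we obtain
$$\int_{S_l}\eta\,\big(\sigma_{ij}\Phi(\mathbf n)-\omega_lZ_l\cdot\mathbf n\big)\,dx\le C\varepsilon|S_l|.\tag{19}$$

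On $S_l$, put $q=\omega_lZ_l/\sigma_{ij}$. By (8), for every $p\in\mathbb R^n$,
$$q\cdot(\mathbf n+p)\le\Phi(\mathbf n+p)\le\Phi(\mathbf n)+\nabla\Phi(\mathbf n)\cdot p+C|p|^2 .$$
Choosing $p=(q-\nabla\Phi(\mathbf n))/(2C)$ gives
$$|q-\nabla\Phi(\mathbf n)|^2\le4C\,\big(\Phi(\mathbf n)-q\cdot\mathbf n\big).$$
So (19) and the Cauchy–Schwarz inequality yield
$$\int_{Q_{3r}}\big|Z_l-\sigma_{ij}\,\omega_l\nabla\Phi(\mathbf n)\big|\,dx\le C\sqrt\varepsilon\,|S_l|.\tag{20}$$

The sum $\sum_l\omega_l$ telescopes to $1_{\{z<f_L\}}-1_{\{z<f_0\}}$. The function $\zeta_\alpha\nabla\varphi$ varies by $O(\varepsilon)$ along vertical segments in $\{|z|\le\varepsilon r\}$. Using (20) and then (18),
$$\begin{aligned}\int\zeta_\alpha\nabla\varphi\cdot Z\,dx&=\sigma_{ij}\int(\zeta_\alpha\nabla\varphi)(y,f_L)\cdot\nabla\Phi(\mathbf n)\,(f_L-f_0)\,dy+O(\sqrt\varepsilon)\sum_l|S_l|\\&=h\int\zeta_\alpha\nabla\varphi\cdot A(\nu)H_L\,d\mu_{w_L}+O(\sqrt\varepsilon)\sum_l|S_l| .\end{aligned}$$
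Sum over $\alpha$. By bounded overlap and (13), the errors add up to $O(\sqrt\varepsilon)\Theta$. Using (15) and (16) on $W$, we conclude that
$$\Big|\int Z\cdot\nabla\varphi\,dx-h\int\nabla\varphi\cdot A(\nu)H_L\,d\mu_{w_L}\Big|\le C\sqrt\varepsilon\,\Theta.\tag{21}$$

**Step 4. The dissipation.** By (17) and (18), the two quantities
$$\int\varphi\zeta_\alpha\,c_{w_l}\,dx\qquad\text{and}\qquad\frac{s_l^2}2\int\varphi\zeta_\alpha|H_l|^2\,d\mu_{w_l}$$
both equal $\frac{\sigma_{ij}}2\int(\varphi\zeta_\alpha)(y,f_l)\,|f_l-f_0|^2dy$, up to an error of at most
$$C\varepsilon\int_{|y|<3r}|f_l-f_0|^2\,dy\le C\varepsilon\int_{Q_{10r}}c_{w_l}\,dx .$$
Sum over $\alpha$, use $\frac12|H_l|^2\ge H_l\cdot X-\frac12|X|^2$, and multiply by $a_l$. Since $a_lD(w_l)\le\Delta$ and $a_ls_l^2\le h$, estimate (15) gives
$$a_l\int\varphi\,c_{w_l}\,dx\ge a_ls_l^2\int\varphi\Big(H_l\cdot X-\tfrac12|X|^2\Big)d\mu_{w_l}-C\sqrt\varepsilon\,\Theta.\tag{22}$$

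Insert (21) and (22) into (11) with $\psi=\varphi$, and drop the term $\int\varphi\,d\lambda\ge0$. ∎

## 7. Proof of Theorem 1

Write $\mathcal E_0=\mathcal E(u^\circ)$. Let $\Delta_k$ and $\Theta_k$ be the quantities of Section 5 at step $k$. They do not depend on $L$, and
$$\sum_k\Delta_k\le\mathcal E_0,\qquad\sum_{2\le k\le T/h}\Theta_k\le(T+1)\,\mathcal E_0.\tag{23}$$

**Step 1. Compactness and part (a).** Consider the first step of the scheme. By (2), for every $\tau>0$,
$$|\{u^1\ne u^\circ\}|\le|\{\operatorname{dist}(\cdot,\Gamma_{u^\circ})<\tau\}|+Ch\mathcal E_0/\tau .$$
Since $\Gamma_{u^\circ}$ is compact and null, $u^1\to u^\circ$ in $L^1$. Since $\mathcal E(u^1)\le\mathcal E_0$, lower semicontinuity gives $e_{u^1}\rightharpoonup e_{u^\circ}$.

For $k,q\ge1$, sum (7) over $q$ steps, with $\zeta=1$ and $\tau=\sqrt{h/q}$. This gives
$$|\{u^{k+q}\ne u^k\}|\le C\mathcal E_0\,(q\tau+h/\tau)\le C\mathcal E_0\sqrt{qh}.$$
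BV compactness and the Arzelà–Ascoli argument give the limit $u(t)$ and its Hölder bound.

By (14) with $L=1$ and (23), the functions $t\mapsto\int\psi\,de_{u^h(t)}$ have uniformly bounded variation on $[0,T]$, for each $\psi\in C^1_c$. Apply Helly's theorem to a countable dense set of such $\psi$. Along a subsequence, $e_{u^h(t)}\rightharpoonup e_t$ for all $t$.

Lower semicontinuity gives $e_t\ge e_{u(t)}$. Together with $e_t(\mathbb R^n)\le\mathcal E_0$ and $u(t)\to u^\circ$, it also gives $e_t\rightharpoonup e_{u^\circ}$ as $t\downarrow0$.

**Step 2. The limit varifolds.** Thin the sequence so that the steps $h$ are summable. For $t\in[(k-1)h,kh)$ with $k\ge2$, put $\Theta^h(t)=\Theta_k$. By (23), $\int_h^T\Theta^h\,dt=O(h)$. Hence $\Theta^h(t)\to0$ for a.e. $t$.

Fix $L$ and $1\le l\le L$. For $t$ as above, let $V^h_t$ and $H^h$ be the varifold and the mean curvature of the interpolant $w_l$ at step $k$. Set $V_t^h=0$ for $t<h$. By (14), the energy measure of $V^h_t$ converges to $e_t$ for a.e. $t$. By (13) and (23), the function $J_h(t)=\int|H^h|^2dV^h_t$ satisfies $\int_0^\infty J_h\,dt\le C\mathcal E_0$.

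By Fatou's lemma, for a.e. $t$ there are subsequences along which $J_h(t)$ is bounded. By (K), every varifold limit along such a subsequence is rectifiable, and its energy measure is $e_t$. A rectifiable varifold is determined by its energy measure, because its tangent planes are those of that measure. So there is only one such limit $V_t$, and it does not depend on $l$ or $L$. It is integral in the case stated in (b). Choosing the subsequence measurably in $t$ shows that $t\mapsto V_t$ is measurable.

For continuous $g$ and $M>0$, we have just shown that
$$1_{\{J_h(t)\le M\}}\,\big|V^h_t(g)-V_t(g)\big|\to0\qquad\text{for a.e. }t.$$
The masses are bounded and $|\{J_h>M\}|\le C\mathcal E_0/M$. Hence $V^h_t\,dt\rightharpoonup V_t\,dt$.

By the $L^2$ bound, every weak limit of $H^hV^h_t\,dt$ has the form $HV_t\,dt$ with $H\in L^2(V_t\,dt)$. Since $V_t$ is rectifiable, $H$ is a function of $(x,t)$ only. The first variation formula and the relation $(\mathrm{Id}-\nu\otimes\nu)H^h=0$ pass to the limit. So $H$ is the mean curvature of $V_t$, and it is normal. In particular the limit is unique. For all $t_1<t_2$ and every continuous field $Y(x,\pm\nu,t)$, we get
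$$\int_{t_1}^{t_2}\!\!\int H^h\cdot Y\,dV^h_t\,dt\longrightarrow\int_{t_1}^{t_2}\!\!\int H\cdot Y\,dV_t\,dt.\tag{24}$$

**Step 3. Brakke's inequality.** By approximation we may assume that $\varphi$ is smooth. Let $X(x,t)$ be a smooth compactly supported vector field, and put $\varphi_k=\varphi(\cdot,kh)$. Then
$$\int\varphi_k\,de_{u^k}-\int\varphi_{k-1}\,de_{u^{k-1}}=\int\varphi_k\,d(e_{u^k}-e_{u^{k-1}})+\int_{(k-1)h}^{kh}\!\int\partial_t\varphi\,de_{u^h(t)}\,dt .$$
Estimate the first term on the right by Proposition 5, with $\varphi_k$ and $X(\cdot,kh)$. Sum over $\max\{1,\lfloor t_1/h\rfloor\}<k\le\lfloor t_2/h\rfloor$. By (23), the errors add up to at most $C\sqrt\varepsilon\,(t_2+1)\mathcal E_0$.

Let $h\to0$, using Steps 1 and 2, and then let $\varepsilon\to0$. By (12) and (24),
$$\int\varphi\,de_t\,\Big|_{t_1}^{t_2}\le\int_{t_1}^{t_2}\!\!\int\Big(\Phi(\nu)\partial_t\varphi+\nabla\varphi\cdot A(\nu)H-\beta_L\,\varphi\big(H\cdot X-\tfrac12|X|^2\big)\Big)d\mu_t\,dt .$$
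Now let $X\to H$ in $L^2(\mu_t\,dt)$ and $L\to\infty$. This proves (c). Taking $\varphi=1$ near the cube containing the flow gives the bound on $H$ in (b).

**Step 4. Transport.** We follow the strategy of [MuR, ST]. The tangency argument is of the type used in [ACM]. Put $\mu=\mu_t\,dt$ and $\chi(x,t)=1_{E_i(t)}(x)$.

Let $\zeta\in C_c(\mathbb R^n\times(0,\infty);[0,1])$ and $M\ge1$. Apply (7) at each step with $\tau=Mh$, sum over the steps, and let $h\to0$. This gives
$$\int\zeta\,d|\partial_t\chi|\le CM\int\zeta\,d\mu+C\mathcal E_0/M .$$
Since $M$ is arbitrary, $\partial_t\chi$ is a measure that is absolutely continuous with respect to $\mu$. By (a), $|\nabla\chi|\le C\mu$. Thus $\chi\in BV_{\rm loc}$ and $|D_{x,t}\chi|\ll\mu$.

Let $\mathbf b=(A(\nu)H,\Phi(\nu))$. By (c), the distribution
$$\varphi\mapsto\int\big(\mathbf b\cdot\nabla_{x,t}\varphi-\varphi|H|^2\big)\,d\mu$$
is nonnegative on $\mathbb R^n\times(0,\infty)$. So $\operatorname{div}_{x,t}(\mathbf b\mu)$ is a Radon measure.

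Let $\{g=0\}$ be a piece of a $C^1$ hypersurface in space-time, with $\nabla_{x,t}g\ne0$. Choose $\kappa\in C_c^1(\mathbb R)$ with $\kappa'(0)=1$. Test $\operatorname{div}_{x,t}(\mathbf b\mu)$ with $\tau\varphi\,\kappa(g/\tau)$ and let $\tau\to0$. This gives
$$\int_{\{g=0\}}\varphi\;\mathbf b\cdot\nabla_{x,t}g\,d\mu=0$$
for every test function $\varphi$. So $\mathbf b$ is tangent to every $C^1$ hypersurface at $\mu$-a.e. point of it.

The reduced boundary of $\{\chi=1\}$ is rectifiable, and $|D_{x,t}\chi|\ll\mu$. It follows that $\mathbf b\cdot D_{x,t}\chi=0$, that is,
$$\Phi(\nu)\,\partial_t\chi=\big(A(\nu)H\cdot\nu_i\big)\,\mathcal H^{n-1}\llcorner\partial^*E_i(t)\,dt .$$
By locality of tangent planes, $\nu=\pm\nu_i$ a.e. on $\partial^*E_i(t)$. There $A(\nu)H\cdot\nu_i=\Phi(\nu)\,H\cdot\nu_i$. Dividing by $\Phi(\nu)$ gives (d) in the sense of distributions. The $L^1$ continuity of $u$ extends it to all $t_1<t_2$. ∎

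## 8. Proof of Theorem 2

Let $\Phi=|\cdot|$. Following [FHLS], a *gradient-flow calibration* of $\bar u$ consists of bounded, compactly supported vector fields $\xi_1,\dots,\xi_N$ and $B$ with the following properties.

The $\xi_i$ are Lipschitz in $(x,t)$, and $B$ is uniformly Lipschitz in $x$. The corresponding derivatives are continuous off a closed set whose time slices are $\mathcal H^{n-1}$-null. Put
$$\xi_{ij}=\frac{\xi_i-\xi_j}{\sigma_{ij}},\qquad\delta_{ij}=\min\{1,\operatorname{dist}(\cdot,\Sigma_{ij}(\bar u(t)))\},\qquad D_t=\partial_t+B\cdot\nabla .$$
Then $\xi_{ij}=\nu_{ij}$ on $\Sigma_{ij}(\bar u(t))$, and
$$\begin{gathered}|\xi_{ij}|\le1-c\,\delta_{ij}^2,\qquad\big|D_t|\xi_{ij}|^2\big|\le C\delta_{ij}^2,\\|D_t\xi_{ij}+DB^{\mathsf T}\xi_{ij}|+|B\cdot\xi_{ij}+\operatorname{div}\xi_{ij}|\le C\delta_{ij}.\end{gathered}\tag{25}$$
In this section, constants may depend on the calibration.

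We adapt the relative energy computation of [FHLS]. On $\Sigma_{ij}(u(t))$ write $\xi=\xi_{ij}$, $\nu=\nu_{ij}$, $\delta=\delta_{ij}$ and $H=q\nu$. Define
$$\mathcal R(t)=e_t(\mathbb R^n)-\int\xi\cdot\nu\,d\mu_{u(t)}=(e_t-\mu_{u(t)})(\mathbb R^n)+\int(1-\xi\cdot\nu)\,d\mu_{u(t)} .$$
Both terms on the right are nonnegative, and $\mathcal R(0)=0$.

The three relations below are first obtained for smooth fields. They extend to the calibration by mollification, because $\mu_t\ll\mathcal H^{n-1}$ for a.e. $t$.

First, $\int\xi\cdot\nu\,d\mu_{u(t)}=\sum_i\int_{E_i(t)}\operatorname{div}\xi_i\,dx$. So parts (c) and (d) of Theorem 1 give
$$\mathcal R(t')\le-\int_0^{t'}\Big(\int|H|^2d\mu_t+\int\big(q\operatorname{div}\xi+\partial_t\xi\cdot\nu\big)\,d\mu_{u(t)}\Big)dt .$$
Second, by the definition of $H$,
$$0=\int\big(H\cdot B+\operatorname{div}B-\nu\cdot DB\,\nu\big)\,d\mu_t .$$
Third, the fields $\operatorname{div}(B\otimes\xi_i-\xi_i\otimes B)$ are divergence free, so
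$$0=\int\big((B\cdot\nu)\operatorname{div}\xi+\nu\cdot DB\,\xi-(\xi\cdot\nu)\operatorname{div}B-\nu\cdot(B\cdot\nabla)\xi\big)\,d\mu_{u(t)} .$$

Integrate the last two relations in time and add them to the first. The integrand against $\mu_t-\mu_{u(t)}$ is
$$-|H|^2+H\cdot B+\operatorname{div}B-\nu\cdot DB\,\nu\le C .$$
The integrand against $\mu_{u(t)}$ rearranges to
$$\begin{aligned}&-(q+\operatorname{div}\xi)(q-B\cdot\nu)+(1-\xi\cdot\nu)\operatorname{div}B-(\nu-\xi)\cdot DB\,(\nu-\xi)\\&\qquad-(\nu-\xi)\cdot\big(D_t\xi+DB^{\mathsf T}\xi\big)-\tfrac12D_t|\xi|^2 .\end{aligned}$$
By (25), its first term is at most
$$\tfrac14(\operatorname{div}\xi+B\cdot\nu)^2\le C\big(\delta^2+|\nu-\xi|^2\big).$$
Also by (25), $\delta^2+|\nu-\xi|^2\le C(1-\xi\cdot\nu)$. Hence every term is at most $C(1-\xi\cdot\nu)$.

Therefore $\mathcal R(t')\le C\int_0^{t'}\mathcal R\,dt$. Gronwall's lemma gives $\mathcal R\equiv0$, so $e_t=\mu_{u(t)}$ on $[0,T]$.

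With $V_t=V_{u(t)}$, Theorem 1 says that $u$ is a BV solution of multiphase mean curvature flow. Indeed, the phases have square-integrable normal velocities $H\cdot\nu_i$, these represent the first variation of $\mathcal E(u(t))$, and the sharp energy inequality holds.

We now use two results, proved in [FHLS] for planar strong solutions and in [HL, Theorems 1 and 3] for double bubbles. These flows have gradient-flow calibrations, and every BV solution with the same initial value coincides with them. Hence $u(t)=\bar u(t)$ for a.e. $t\le T$, and by continuity for all $t\le T$. Since the limit does not depend on the subsequence, the whole family converges. ∎
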